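# Boosted loop-erased random walk in dimensions four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cai, Li, Shiraishi and Xia constructed the scaling limit of boosted loop-erased random walk, for every boost, in dimensions two and three. We treat all remaining dimensions, in every bounded Lipschitz domain. Above the spectral threshold, the length of the path is asymptotic to a constant times $N^{d-2}$ for $d\ge5$, and to a constant times $N^2(\log N)^{2/3}$ for $d=4$. Its density and its killing potential both converge to $\Psi^2$, where $\Psi$ solves the Gross–Pitaevskii equation. Seen from a uniformly chosen point, the naturally parametrized curve converges to a stationary diffusion with drift $d^{-1}\nabla\log\Psi$.

## 1. Results

### The model

Let $D\subset\mathbb R^d$ be a bounded connected Lipschitz domain containing $0$, and let $D_N=ND\cap\mathbb Z^d$. Let $S$ be simple random walk from $0$, let $T$ be its exit time from $D_N$, and let $\gamma=\mathrm{LE}(S[0,T])$ be the loop-erased random walk (LERW). Write $K$ for the set of vertices of $\gamma$ other than the last, so $|\gamma|=|K|$. Let $P$ be the transition matrix of $S$ and $P_U$ its restriction to $U$.

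Fix $m\ge0$ and put $q=m^2$, $a=1+q/N^2$. The boosted law $\mathbb P^{(m)}_N$ of [CLSX] has density $Y/Z_N$ with respect to LERW, where
$$
Y(\gamma)=a^{|\gamma|}\exp\Big\{\sum_{1\le j\le N^2}\frac{a^j-1}{j}\operatorname{Tr}P_{D_N}^j-\sum_{j\ge1}\frac{a^j-1}{j}\operatorname{Tr}P^j_{D_N\setminus K}\Big\},\qquad Z_N=\mathbb EY .
$$
Let $H_0=-\Delta/(2d)$ with Dirichlet conditions on $D$, and write $\lambda_1(\cdot)$ for the lowest eigenvalue. Brownian motion $B$ has generator $\Delta/(2d)$ and exit time $T_D$.

### Previous results

The main theorem of Cai, Li, Shiraishi and Xia [CLSX, Theorem 1.1] concerns the unit ball in dimensions $d\in\{2,3\}$. It says that for every $m$ the boosted law is defined for large $N$ and converges in natural parametrization to a tilt of the LERW scaling limit.

For $d\ge4$ and $m=0$, Lawler proved that the limit is Brownian motion [L91]. This extends routinely to $m^2<\lambda_1(H_0)$; see Remark 8. I know of no previous result for $d\ge4$ above this threshold.

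That case is posed as an open problem in [CLSX, §1.5]. The authors ask whether the length is $N^{d-2+o(1)}$ for $d\ge5$, what the logarithmic correction is for $d=4$, what the limiting object is, and whether a killing potential describes it. Theorem 1 answers these questions.

### New results

From now on $d\ge4$. Let $\alpha,\kappa\in(0,\infty)$ be the length and capacity constants of infinite LERW, recalled in (K1) and (K2) below. Put
$$
(\ell_N,s_N)=\Big(\alpha,\ \frac{N^{d-4}}{\alpha\kappa}\Big)\quad(d\ge5),\qquad
(\ell_N,s_N)=\Big(\frac{\alpha}{(2\log N)^{1/3}},\ \frac{2\log N}{\alpha\kappa}\Big)\quad(d=4),
$$
and define
$$
n_N=N^2s_N,\qquad \nu_N=\frac1{n_N\ell_N}\sum_{x\in K}\delta_{x/N}.
$$
If $m^2>\lambda_1(H_0)$, let $\Psi\in H_0^1(D)$ be the unique bounded positive solution of
$$
-\frac1{2d}\Delta\Psi+\Psi^3=m^2\Psi .
$$
Otherwise put $\Psi=0$.

**Theorem 1.** *For every $d\ge4$ and $m\ge0$, the law $\mathbb P_N^{(m)}$ is defined for all large $N$, and the following hold under it.*

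**(a)** *$s_N^{-1}\log Z_N\to\frac12\int\Psi^4$.*

**(b)** *$\nu_N\to\Psi^2dx$ weakly, in probability. In particular, in probability,*
$$
\frac{|\gamma|}{N^{d-2}}\to\frac1\kappa\int\Psi^2\quad(d\ge5),\qquad
\frac{|\gamma|}{N^2(\log N)^{2/3}}\to\frac{2^{2/3}}\kappa\int\Psi^2\quad(d=4).
$$

**(c)** *In probability, $N^2(I-P_{D_N\setminus K})$ converges to $H_0+\Psi^2$ in the strong resolvent sense. Its lowest eigenvalue converges to $\max\{m^2,\lambda_1(H_0)\}$.*

**(d)** *Suppose $m^2>\lambda_1(H_0)$, and let $U$ be uniform on $\{0,\dots,|\gamma|-1\}$. Then $(N^{-1}\gamma_{(U+\lfloor u\ell_NN^2\rfloor)\wedge|\gamma|})_{u\ge0}$ converges in law, locally uniformly, to the stationary diffusion $\mathcal X$ with generator $\frac1{2d}\Delta+\frac1d\nabla\log\Psi\cdot\nabla$.*

Explicitly, the law of $\mathcal X$ on $[0,R]$ is given by
$$
\mathbb EF(\mathcal X)=\|\Psi\|_2^{-2}\int_D\Psi(x)\,\mathbb E_x\Big[F(B)\,e^{\int_0^R(q-\Psi^2(B_u))du}\,\Psi(B_R);\,T_D>R\Big]dx. \tag{1.1}
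$$
Above the threshold the natural duration of the curve diverges, and (d) describes the curve from a typical point. I do not identify the law of its initial segment at the origin in that regime.

The proof also gives a large deviation principle for ordinary LERW. Let $\mathcal E(\phi)=\frac1{2d}\int|\nabla\phi|^2$. For a finite measure $\mu$ on $\overline D$, set
$$
\mathcal I(\mu)=\mathcal E(\phi)+\tfrac12\int\phi^4\quad\text{if }\mu=\phi^2dx\text{ with }0\le\phi\in H_0^1(D),
$$
and $\mathcal I(\mu)=\infty$ otherwise.

**Theorem 2.** *For ordinary LERW in $d\ge4$, $\nu_N$ satisfies a large deviation principle in the weak topology, with speed $s_N$ and rate function $\mathcal I$.*

### Method and credit

We compare the boosted law with a random walk that erases no long loop. Such a walk must avoid its own earlier loop erasure. That obstacle acts as a potential equal to the walk's occupation density, which produces the quartic term in $\mathcal I$.

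Decomposing LERW into blocks at cut times follows [L91, Sch]. Replacing small obstacles by a potential is classical [CM]. The upper bound uses the Donsker–Varadhan method [DV]. The lower bound combines a skeleton walk, as in [BBH], with the Lovász local lemma. A Gross–Pitaevskii functional also arises for repelling Brownian paths in [ABK].

## 2. Preliminaries

We omit integer parts in time indices. Put
$$
c_N=N^{d-4}/s_N,\qquad \tau=\lfloor N^2(\log N)^{-1/4}\rfloor,\qquad L[i,j)=\frac1{n_N}\sum_{i\le k<j}\delta_{S_k/N}.
$$
Note that $n_Nc_N=N^{d-2}$. Let $X_u=S_{uN^2}/N$, linearly interpolated.

### Retained times

For a path $\omega$, put $r_{-1}=-1$ and let $r_k$ be the last visit to $\omega_{r_{k-1}+1}$. These are the *retained times*, and $\mathrm{LE}(\omega)=(\omega_{r_k})_{k\ge0}$. A path is **tame** if every $\tau+1$ consecutive times contain a retained time. A time $c$ is a *cut time* if the path up to $c$ is disjoint from the path after $c$.

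The following facts are immediate from the recursion.

* **(T1)** If $i\le j$ are retained, the retained times of $\omega[i,j]$ are those of $\omega$ in $[i,j]$.
* **(T2)** If $r\le n$ is retained, $\omega$ and $\omega[0,n]$ have the same retained times up to $r$.
* **(T3)** Cut times are retained.

In particular, an initial segment of a tame path is tame. So is any segment of it that starts at a retained time.

### Capacity

Let $G=(I-P)^{-1}$. For finite $A$, let $e_A(x)=1_A(x)\mathbb P_x(S[1,\infty)\cap A=\varnothing)$ and $\operatorname{cap}A=\sum_xe_A(x)$. Then $u_A=Ge_A$ is the probability of hitting $A$, and $\langle u_A,(I-P)u_A\rangle=\operatorname{cap}A$.

Capacity is monotone and subadditive, and $e_A(A')\le\operatorname{cap}A'$ for $A'\subset A$. The Green function bound and the Sobolev inequality give
$$
u_A(x)\le C\operatorname{cap}(A)\operatorname{dist}(x,A)^{2-d},\qquad \#\{u_A>\varepsilon\}\le C_\varepsilon(\operatorname{cap}A)^{d/(d-2)}. \tag{2.1}
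$$

### Known estimates

Let $\rho_n$ be the number of retained times of the infinite walk in $[0,n]$.

* **(K1)** In probability, $\rho_n/n\to\alpha$ for $d\ge5$, and $\rho_n(\log n)^{1/3}/n\to\alpha$ for $d=4$. These ratios have bounded expectations. See [L91, §7.7] and [L95]. For the constant in $d=4$, see [LSW, Theorem 1.1] and [Liu, Lemma 2.3].
* **(K2)** Almost surely, the capacity of the first $k$ steps of infinite LERW is asymptotic to $\kappa k$ for $d\ge5$, and to $\kappa k(\log k)^{-2/3}$ for $d=4$ [Mar, §§1.2–1.3]. For positivity of $\kappa$, see [HS].
* **(K3)** In $d=4$, $\mathbb E\operatorname{cap}S[0,n]\le Cn/\log n$ [ASS]. If $3\le i\le j-j(\log j)^{-6}$, the infinite walk has no cut time in $[i,j]$ with probability at most $C\log\log j/\log j$ [L91, Lemma 7.7.4].

We need three consequences.

First, let $g_n$ be the longest run of times in $[0,n]$ without a cut time. A union bound in (K3) gives, for large $n$,
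$$
\mathbb P\big(g_n>n(\log n)^{-1/2}\big)\le(\log n)^{-2/5}. \tag{2.2}
$$
Also, with probability tending to one there is a cut time in $[n-n(\log n)^{-2},n]$. Both statements hold for $d\ge5$ as well. Indeed, a cut time of the walk formed by the steps in the first four coordinates gives a cut time of $S$. The clock of that walk is linear up to an error $n^{2/3}$, except with stretched-exponentially small probability.

Second, the cut time near $n$ lets us compare $\mathrm{LE}(S[0,n])$ with infinite LERW. By (K1) and (K2), for $n=N^{2+o(1)}$,
$$
\frac{\#\mathrm{LE}(S[0,n])}{n\ell_N}\to1,\qquad \frac{\operatorname{cap}\mathrm{LE}(S[0,n])}{nc_N}\to1\quad\text{in probability}. \tag{2.3}
$$

Third, for an integer interval $I$ put $\rho^*(I)=\max_{[i,j]\subset I}\#\mathrm{LE}(S[i,j])$. By (T1), any segment of $S$ has at most $\rho^*(I)$ retained times in $I$. Hence $\rho^*$ is subadditive. There is a constant $C_0$ such that, for fixed $t_*$ and outside an event of probability $e^{-\omega_Ns_N}$ with $\omega_N\to\infty$,
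$$
\operatorname{cap}S(I)\le C_0|I|c_N,\qquad \rho^*(I)\le C_0|I|\ell_N\qquad\text{for all }I\subset[0,2t_*n_N]\text{ with }|I|\ge\tau. \tag{2.4}
$$
This is trivial for $d\ge5$. For $d=4$, cover $I$ by consecutive pieces of length $k=\lfloor N\rfloor$. Since $\rho^*([0,k])\le\rho_k+2g_k+2$, the two quantities have means at most $Ckc_N$ and $Ck\ell_N$ on each piece, by (K1), (K3) and (2.2). They are independent between pieces and bounded by $k$. Hoeffding's inequality and a union bound give failure probability at most $e^{-\sqrt N}$.

### The variational problem

Suppose $q>\lambda_1(H_0)$. The direct method gives a nonzero minimizer $\Psi\ge0$ of $\mathcal E(\phi)+\frac12\int\phi^4-q\int\phi^2$, and truncation gives $\Psi\le\sqrt q$. It solves the stated equation, is positive in $D$, and extends continuously by zero. Being positive, it is the ground state of
$$H=H_0+\Psi^2-q,$$
with simple isolated eigenvalue $0$. If $q\le\lambda_1(H_0)$, then $\Psi=0$ and again $H\ge0$.

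For $\mu_i=\phi_i^2dx$ with $0\le\phi_i\in H^1_0(D)$, put
$$
\mathcal I_r(\mu_1,\dots,\mu_r)=\sum_i\mathcal E(\phi_i)+\tfrac12\int\Big(\sum_i\phi_i^2\Big)^2,
$$
and put $\mathcal I_r=\infty$ otherwise. This is weakly lower semicontinuous, by Rellich's theorem and Fatou's lemma. Write $|\mu|$ for total mass. Completing the square gives
$$
q\sum_i|\mu_i|-\mathcal I_r=\tfrac12\int\Psi^4-\sum_i\langle\phi_i,H\phi_i\rangle-\tfrac12\int\Big(\sum_i\phi_i^2-\Psi^2\Big)^2. \tag{2.5}
$$
So the maximum is $\frac12\int\Psi^4$. Among tuples of equal masses, it is attained only at $\mu_1=\dots=\mu_r=r^{-1}\Psi^2dx$. The same identity applies to any bounded positive solution, which proves uniqueness of $\Psi$.

## 3. Reduction to tame walks

Let $\Lambda(K)$ be the lowest eigenvalue of $N^2(I-P_{D_N\setminus K})$. Let $\mathcal T$ be the event that $S[0,T]$ is tame.

**Lemma 3.** *Uniformly in $\gamma$,*
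$$
Y(\gamma)=e^{o(s_N)}\,e^{-\mathcal J(K)}\,\mathbb E[a^T;\mathcal T\mid\gamma],\qquad
\mathcal J(K)=\sum_{j>N^2}\frac{a^j-1}j\operatorname{Tr}P^j_{D_N\setminus K}\in[0,\infty].
$$
*If $\Lambda(K)\ge q+\varepsilon$, then $\mathcal J(K)\le C_\varepsilon$.*

*Proof.* Let $U_k=D_N\setminus\{\gamma_0,\dots,\gamma_{k-1}\}$. Given $\gamma$, the loops erased at its vertices are independent. The $k$-th is a loop at $\gamma_k$ in $U_k$, with probability proportional to its walk weight [LL, §9.5].

Its length $\xi_k=r_k-r_{k-1}-1$ therefore has generating function proportional to
$$
\frac{\det(I-zP_{U_{k+1}})}{\det(I-zP_{U_k})}=\exp\sum_j\mu_{kj}z^j,\qquad
\mu_{kj}=\frac{\operatorname{Tr}P_{U_k}^j-\operatorname{Tr}P^j_{U_{k+1}}}j\ge0 .
$$
Comparing coefficients and telescoping give, respectively,
$$
\mu_{kj}\le P^j(0,0)\le Cj^{-d/2},\qquad \sum_k\mu_{kj}\le CN^dj^{-1-d/2}.
$$
Let $\tilde\xi_k=\sum_{j\le\tau}j\,\Pi_{kj}$, where the $\Pi_{kj}$ are independent Poisson variables of means $a^j\mu_{kj}$. Then
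$$
\mathbb E[a^{\xi_k};\xi_k\le\tau\mid\gamma]=\exp\Big\{\sum_{j\le\tau}(a^j-1)\mu_{kj}-\sum_{j>\tau}\mu_{kj}\Big\}\,\mathbb P(\tilde\xi_k\le\tau). \tag{3.1}
$$
We have $\mathbb E\tilde\xi_k\le C\log N$. Bounding the $d$-th moment by the moment–cumulant formula and Hölder's inequality gives
$$
\mathbb P(\tilde\xi_k>\tau)\le C\tau^{-d}\Big(\sum_{j\le\tau}j^d\mu_{kj}+(\log N)^d\Big).
$$
These probabilities tend to zero uniformly. Their sum over $k$, and also $\sum_k\sum_{j>\tau}\mu_{kj}$, are at most
$$CN^d\tau^{-d/2}\le C(\log N)^{d/8}=o(s_N).$$
Now multiply (3.1) over $k$. Since $T=|\gamma|+\sum_k\xi_k$ and $a^j\le e^q$ for $j\le N^2$, the first claim follows.

For the second, let $j_0=2\lfloor N^2/2\rfloor$. Then $\operatorname{Tr}P_{D_N\setminus K}^{j_0}\le C$, so $\operatorname{Tr}P^j_{D_N\setminus K}\le Ce^{-\Lambda(K)(j-j_0)/N^2}$ for $j\ge j_0$. Sum over $j$. ∎

## 4. Obstacles that act as a potential

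Identify a lattice function $f$ with $x\mapsto f(\lfloor Nx\rfloor)$, and put $\mathcal E_N(f,g)=N^{2-d}\langle f,(I-P)g\rangle$. For $0\le V\in L^1(D)$, let $\mathcal E_V(f)=\mathcal E(f)+\int Vf^2$, with value $\infty$ outside $H_0^1(D)$. The space $C_c^\infty(D)$ is a core for this form.

Functions supported in $D_N$ with bounded $\mathcal E_N$ are precompact in $L^2$. Their limits lie in $H_0^1(D)$ because $D$ is Lipschitz.

We write $K_N\rightsquigarrow V$ if the following hold for functions $f_N$ supported in $D_N\setminus K_N$.

* **(H1)** If $f_N\to f$ in $L^2$, then $\liminf\mathcal E_N(f_N)\ge\mathcal E_V(f)$.
* **(H2)** Each $f\in C_c^\infty(D)$ is an $L^2$ limit of such functions with $\limsup\mathcal E_N(f_N)\le\mathcal E_V(f)$.

For bounded continuous $\Phi$ on $C([0,R_0],\mathbb R^d)$, define
$$
\Gamma(V,\Phi)=\limsup_{R\to\infty}\frac1R\log\int_D\mathbb E_x\Big[e^{\int_0^{R-R_0}\Phi(B_{u+\cdot})du-\int_0^RV(B_u)du};T_D>R\Big]dx .
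$$
If $\Phi(\omega)=-w(\omega_0)$ with $w$ bounded and continuous, the Feynman–Kac formula gives $\Gamma(V,\Phi)\le-\lambda_1(H_0+V+w)$.

**Lemma 4.** *Suppose $K_N\rightsquigarrow V$. Then $N^2(I-P_{D_N\setminus K_N})\to H_0+V$ in the strong resolvent sense, and $\Lambda(K_N)\to\lambda_1(H_0+V)$. For $\sigma>0$,*
$$
\limsup\frac1{s_N}\log\max_x\mathbb E_x\Big[e^{\int_0^{\sigma s_N-R_0}\Phi(X_{u+\cdot})du};\,S[0,\sigma n_N]\subset D_N\setminus K_N\Big]\le\sigma\,\Gamma(V,\Phi). \tag{4.1}
$$

*Proof.* Conditions (H1), (H2) and precompactness give Mosco convergence of the forms and convergence of the minimal Rayleigh quotients. Mosco convergence implies strong convergence of resolvents and semigroups [Mos].

It follows that, for bounded continuous $F$ on $C([0,R],\mathbb R^d)$,
$$
N^{-d}\sum_x\mathbb E_x\big[F(X);S[0,RN^2]\subset D_N\setminus K_N\big]\to\int_D\mathbb E_x\big[F(B)e^{-\int_0^RV(B_u)du};T_D>R\big]dx. \tag{4.2}
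$$
Indeed, for the continuous-time walk, semigroup convergence and the Feynman–Kac formula identify the finite-dimensional marginals. Domination by the free walk gives tightness. The Poisson clock can then be removed, since survival is monotone in time and its limiting mass is continuous in $R$.

To prove (4.1), cut time into pieces of $(R+1)N^2$ steps. In each piece drop the constraint during the first $N^2$ steps, and bound that transition kernel by $CN^{-d}$. By (4.2), each piece then contributes at most $C$ times the integral in the definition of $\Gamma$, with $C$ independent of $R$. Let $N\to\infty$ and then $R\to\infty$. ∎

## 5. A tame loop erasure acts as its occupation density

**Proposition 5.** *Fix $t_*,\Theta<\infty$. There are events $\Omega_N$, depending only on the increments of $S$, with $\mathbb P(\Omega_N^c)\le e^{-\Theta s_N}$ for large $N$ and with the following property.*

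*Along any sequence $N\to\infty$, take paths in $\Omega_N$ and times $n'\le n\le t_*n_N$. Suppose that $S[0,n]$ is tame, $S[0,n')\subset D_N$, and $L[0,n')\to\mu$. Let $K_N$ be the set of vertices of $\mathrm{LE}(S[0,n])$ whose retained time is less than $n'$. Then:*

1. *$(n_N\ell_N)^{-1}\sum_{x\in K_N}\delta_{x/N}\to\mu$;*
2. *if $\mu=V\,dx$, then $K_N\rightsquigarrow V$.*

*Proof.* **Step 1: good blocks.** Let $b=\lfloor N^2(\log N)^{-1/8}\rfloor$, so that $\tau\ll b\ll N^2$. For $0\le j\le t_*n_N/b$, block $j$ is the path $S[jb,(j+1)b]$. Let $\eta_j$ be the vertex set of $\mathrm{LE}(S[jb+\tau,(j+1)b])$. Call the block *good* if:

* every $\tau$ consecutive times in it contain a cut time of the block;
* $|\eta_j|/(b\ell_N)$ and $\operatorname{cap}(\eta_j)/(bc_N)$ are within $\varepsilon_N$ of $1$;
* its diameter is at most $\varepsilon_NN$.

By (2.2) and (2.3), we can choose $\varepsilon_N\to0$ so that a block is bad with probability at most $\varepsilon_N$. These events are independent, and there are of order $s_N(\log N)^{1/8}$ blocks. By Hoeffding's inequality, the fraction of bad blocks is at most $\varepsilon_N+(\log N)^{-1/32}$, except with probability $\exp\{-cs_N(\log N)^{1/16}\}$. We include this event and (2.4) in $\Omega_N$.

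**Step 2: crowded blocks.** Let $e_j=e_{\eta_j}$ if $\operatorname{cap}\eta_j\le2bc_N$, and $e_j=0$ otherwise. For $M\ge1$ put
$$
G_M=(I-P+MN^{-2})^{-1}\le G,\qquad \chi_j=\frac1{bc_N}\Big\langle e_j,G_M\sum_{i<j}e_i\Big\rangle .
$$
Call $j$ *$M$-crowded* if $\chi_j>M^{-1/2}$.

Let $p=\lceil N^2/b\rceil$, and let $\mathcal F_k$ be the filtration of the walk, trivial for $k<0$. The measure $e_j$ is the translate by $S_{jb+\tau}$ of a measure independent of $\mathcal F_{jb+\tau}$. The heat kernel bound therefore gives
$$
\mathbb E[e_j(x)\mid\mathcal F_{(j-p)b}]\le Cbc_NN^{-d}\quad(j\ge p),\qquad \mathbb E[Ge_j(x)\mid\mathcal F_{jb}]\le Cbc_N\tau^{1-d/2}.
$$
Use the first bound for the $e_i$ with $i<j-p$. Their total mass is at most $CN^{d-2}$, and $G_M1=N^2/M$. Use the second for the remaining $e_i$, whose total mass is at most $CN^2c_N$. This yields
$$
\mathbb E[\chi_j\mid\mathcal F_{(j-p)b}]\le\frac CM+\frac{C(\log N)^{(d-2)/8}}{s_N}=\frac CM+o(1).
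$$
So for $N\ge N(M)$, the conditional probability that $j$ is crowded is at most $CM^{-1/2}$, with $C$ independent of $M$.

Split the indices into residue classes modulo $p+1$, each of size $O(s_N)$. Successive conditioning within each class, followed by convexity, gives
$$
\mathbb E\exp\Big\{\frac{\log M}{2(p+1)}\,\#\{j:\ j\text{ is $M$-crowded}\}\Big\}\le e^{C's_N}.
$$
Choose $M_l$ with $\log M_l=2l(C'+\Theta+l)$. For $N\ge N(M_l)$, more than $(p+1)s_N/l$ blocks are $M_l$-crowded with probability at most $e^{-(\Theta+l)s_N}$. Exclude these events from $\Omega_N$, for all $l\ge1$ with $N\ge N(M_l)$.

This completes the definition of $\Omega_N$, and $\mathbb P(\Omega_N^c)\le e^{-\Theta s_N}$ for large $N$. On $\Omega_N$, for each fixed $l$ and large $N$, at most a fraction $C/l$ of the blocks is $M_l$-crowded.

**Step 3: length and capacity.** Let $K^j$ be the part of $K_N$ retained during $[jb,(j+1)b)$. Consider only blocks that start before $n'$, and count a last incomplete block as bad. By (2.4), every block satisfies $|K^j|\le Cb\ell_N$ and $\operatorname{cap}K^j\le Cbc_N$.

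Let block $j$ be good. By tameness there are retained times $r,r'$ within $\tau$ of its two ends. There are also cut times $c,c'$ of the block, within $2\tau$ of its ends, with $r\le c\le c'\le r'$. By (T1) and (T3), the paths $S[0,n]$ and $S[jb+\tau,(j+1)b]$ have the same retained times in $[c,c']$. Hence, by (2.4),
$$
|K^j\triangle\eta_j|\le C\tau\ell_N,\qquad \operatorname{cap}(K^j\triangle\eta_j)\le C\tau c_N. \tag{5.1}
$$
Good blocks have diameter $o(N)$, and bad blocks form a vanishing fraction. This proves assertion 1, and also
$$
N^{2-d}\sum_j\operatorname{cap}(K^j)\,\delta_{S_{jb}/N}\to\mu. \tag{5.2}
$$

**Step 4: proof of (H2).** Let $v_j=(u_{K^j}-\varepsilon)_+/(1-\varepsilon)$ and $v=\max_jv_j$. Then $f_N=f(\cdot/N)(1-v)$ vanishes on $K_N$.

We have $\max_j\operatorname{cap}K^j=o(N^{d-2})$ and $\sum_j\operatorname{cap}K^j=O(N^{d-2})$. By (2.1), each $v_j$ is supported within distance $o(N)$ of $K^j$, and $|\operatorname{supp}v|=o(N^d)$. In particular $f_N\to f$.

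On every edge, $|\nabla v|^2\le\sum_j|\nabla v_j|^2$. Also $\mathcal E_N(v_j)\le(1-\varepsilon)^{-2}N^{2-d}\operatorname{cap}K^j$. Expand $\mathcal E_N(f_N)$ by the product rule. The cross term is at most $C\mathcal E_N(v)^{1/2}(N^{-d}|\operatorname{supp}v|)^{1/2}=o(1)$. So (5.2) gives
$$
\limsup\mathcal E_N(f_N)\le\mathcal E(f)+(1-\varepsilon)^{-2}\int Vf^2 .
$$
Let $\varepsilon\to0$ diagonally.

**Step 5: proof of (H1).** We may assume that $\mathcal E_N(f_N)$ converges to a finite limit. By truncation, we may also assume that the $f_N$ are uniformly bounded.

Fix $M=M_l$. Let $e=\sum_je_j1_{K^j}$, summed over the good blocks that are not $M$-crowded. By (5.1), $e_j(K^j)=(1+o(1))bc_N$ for these blocks. So along a subsequence the rescaled measures $N^{2-d}e$ converge to $V_l\,dx$, where $0\le V_l\le V$ and $\int(V-V_l)\le C/l$.

Take $g\in C_c^\infty(D)$, viewed on the lattice, and put $v=G_M(ge)$. We make three estimates.

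First, $f_Ne=0$, so
$$
\mathcal E_N(f_N,v)=-N^{2-d}\langle MN^{-2}G_Mf_N,\,ge\rangle\to-\int(R_Mf)\,gV_l,
$$
where $R_M=M(M-\Delta/(2d))^{-1}$ on $\mathbb R^d$. Here $MN^{-2}G_Mf_N\to R_Mf$ uniformly, because the kernels converge in $L^1$ by the local limit theorem.

Second, $G_Me_j\le1$. Use this for the diagonal terms, and $\chi_j\le M^{-1/2}$ for the others:
$$
\mathcal E_N(v)\le N^{2-d}\langle ge,G_M(ge)\rangle\le N^{2-d}\langle g^2,e\rangle+C_gM^{-1/2}.
$$

Third,
$$
|\mathcal E_N(g,v)|\le N^{2-d}\|(I-P)g\|_\infty\sum_x|v(x)|\le C_g/M .
$$

Expanding $\mathcal E_N(f_N-g+v)\ge0$ now gives
$$
\lim\mathcal E_N(f_N)\ge2\mathcal E(f,g)-\mathcal E(g)+\int(2gR_Mf-g^2)V_l-C_gM^{-1/2}.
$$
As $l\to\infty$, $R_Mf\to f$ boundedly and in measure. The right side therefore tends to $2\mathcal E_V(f,g)-\mathcal E_V(g)$. Let $g\to f$ in the form norm. ∎

## 6. The upper bound

Fix $r\ge1$. Let $\mathbf L(n)$ be the tuple of occupation measures $L$ of the $r$ consecutive equal parts of $[0,n)$.

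**Proposition 6.** *For every weakly closed set $\mathcal C$ of $r$-tuples of finite measures on $\overline D$,*
$$
\limsup\frac1{s_N}\log\mathbb E[a^T;\mathcal T,\ \mathbf L(T)\in\mathcal C]\le\sup_{\mathcal C}\Big(q\sum_i|\mu_i|-\mathcal I_r\Big).
$$

*Proof.* We first prove a fixed-time bound. For $t>0$,
$$
\limsup\frac1{s_N}\log\max_x\mathbb P_x\big(S[0,tn_N]\text{ is tame and lies in }D_N,\ \mathbf L(tn_N)\in\mathcal C\big)\le-\inf_{\mathcal C}\mathcal I_r. \tag{6.1}
$$
Call the left side $-\zeta$, and assume $\zeta<\infty$. Take $\Omega_N$ from Proposition 5 with $t_*=t$ and $\Theta>\zeta$.

**Step 1: each segment avoids the past.** Let $k$ be a multiple of $r$, and split time into $k$ equal segments. By compactness there are, along a subsequence, starting points and events $E_N\subset\Omega_N$ such that:

* $E_N$ is contained in the event in (6.1), and $s_N^{-1}\log\mathbb P(E_N)\to-\zeta$;
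* uniformly on $E_N$, the occupation measures of the segments converge to measures $\mu_1,\dots,\mu_k$ of mass $t/k$.

Let $n_i$ be the starting time of segment $i$. Let $C_i$ be the set of vertices retained by the whole path before time $n_i-\tau$. On $E_N$ there is a retained time in $[n_i-\tau,n_i]$ for $i\ge2$. So by (T2), $C_i$ is determined by $S[0,n_i]$. Retained times are last visits, so segment $i$ avoids $C_i$.

Suppose inductively that $\mu_j=\phi_j^2dx$ for $j<i$, and put $V_i=\sum_{j<i}\phi_j^2$. By Proposition 5, $C_i\rightsquigarrow V_i$ for every choice of paths in $E_N$.

Condition on any history $S[0,n_i]$ that extends to a path in $E_N$. By (4.1), for every $w\in C(\overline D)$, the probability that the history through segment $i$ still extends to a path in $E_N$ is at most
$$
\exp\Big\{-s_N\Big(\frac tk\lambda_1(H_0+V_i+w)-\int w\,d\mu_i-o(1)\Big)\Big\}.
$$
This is uniform in the history, because Lemma 4 applies to the worst sequence of histories.

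Consider the functional $\phi^2dx\mapsto\mathcal E_{V_i}(\phi)$ on measures of mass $t/k$, extended by $\infty$. It is convex and weakly lower semicontinuous. By the Rayleigh principle and convex duality, its value at $\mu_i$ equals
$$
\sup_w\Big(\frac tk\lambda_1(H_0+V_i+w)-\int w\,d\mu_i\Big).
$$
Since $\zeta<\infty$, we get $\mu_i=\phi_i^2dx$ with $\phi_i\in H_0^1(D)$, and the induction continues. Multiplying the conditional bounds gives
$$
\zeta\ge\sum_i\mathcal E(\phi_i)+\sum_{j<i}\int\phi_i^2\phi_j^2. \tag{6.2}
$$

**Step 2: the diagonal terms.** Let $f_i=\min\{\phi_i^2,k^{-1/2}\}$. Then $\sum_i\int f_i^2\le tk^{-1/2}$, so (6.2) implies
$$
\zeta\ge\sum_i\mathcal E(\phi_i)+\tfrac12\int\Big(\sum_if_i\Big)^2-\tfrac12tk^{-1/2}.
$$
The set $\{\phi_i^2>k^{-1/2}\}$ has volume at most $tk^{-1/2}$. The Hölder and Sobolev inequalities give
$$
\sum_i\int(\phi_i^2-f_i)\le C(tk^{-1/2})^{2/d}\sum_i\mathcal E(\phi_i)\le C\zeta\,(tk^{-1/2})^{2/d}.
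$$
Add the $\mu_i$ in $r$ consecutive groups. The resulting tuple lies in $\mathcal C$, and grouping does not increase the total Dirichlet energy. Let $k\to\infty$. Rellich's theorem and Fatou's lemma produce a tuple in $\mathcal C$ with $\mathcal I_r\le\zeta$. This proves (6.1).

**Step 3: the exit time.** Since $\mathcal I(\mu)\ge|\mu|^2/(2|D|)$, a path of length $t_0n_N$ is tame and lies in $D_N$ with probability at most $\exp\{-s_N(t_0^2/(2|D|)-o(1))\}$.

On $\mathcal T\cap\{T\ge2jt_0n_N\}$, each of the first $j$ intervals of length $2t_0n_N$ contains such a path. It can be started at a retained time among the first $\tau+1$ times of the interval. Now $\tau+1\le e^{Cs_N}$, also when $d=4$. So for $t_0$ large, a union bound and the Markov property give
$$
\mathbb P(\mathcal T,\ T\ge2jt_0n_N)\le e^{-j(2qt_0+1)s_N}\qquad(j\ge1).
$$
Hence $\mathbb E[a^T;\mathcal T,\,T>t_*n_N]$ decays at an arbitrarily large exponential rate when $t_*$ is large.

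Split the remaining values of $T/n_N$ into intervals $(j\varepsilon,(j+1)\varepsilon]$. On each, $S[0,j\varepsilon n_N]$ is tame and lies in $D_N$, and $\mathbf L(j\varepsilon n_N)$ is within $C_r\varepsilon$ of $\mathbf L(T)$ in total variation. Apply (6.1) to the tuples of total mass $j\varepsilon$ in a closed neighbourhood of $\mathcal C$; the bound is trivial for $j=0$. Finally let $\varepsilon\to0$, using compactness and lower semicontinuity. ∎

## 7. The lower bound

Call $\phi$ a *trial function* if $0\le\phi\in C_c^\infty(D)$ and $\{\phi>0\}$ is connected and contains $0$. Every nonnegative function in $H_0^1\cap L^4$ is a limit of trial functions in that space. If the function is bounded, the approximations can be taken uniformly bounded.

**Proposition 7.** *For each trial function $\phi$ there are events $E_N\subset\mathcal T$, on which $L[0,T)\to\phi^2dx$ uniformly, such that*
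$$
\liminf s_N^{-1}\log\mathbb P(E_N)\ge-\mathcal I(\phi^2dx).
$$

*Proof.* Write $\phi=\sqrt t\,\varphi$ with $\|\varphi\|_2=1$. We fix $h$ small, then $\theta\le h$ small depending on $h$, and then let $N\to\infty$. Constants $C$ do not depend on $h$ or $\theta$. Put $n=2\lfloor hN^2/2\rfloor$ and $J=\lfloor ts_N/h\rfloor$.

**Step 1: the skeleton.** Let $p_h$ be the Brownian transition density. On pairs of points of $\theta\mathbb Z^d\cap\{\varphi>0\}$, define the symmetric probability measure
$$
\pi(z,z')=c\,\theta^{2d}\varphi(z)p_h(z,z')\varphi(z')\,1\{|z-z'|\le h^{1/3}\}.
$$
For small $\theta$, Riemann approximation gives $\log c=h\mathcal E(\varphi)+O(h^2)$. The marginal satisfies $\pi(z)=\theta^d\varphi(z)(\varphi(z)+O(h^{1/3}))$.

The chain with kernel $\pi(z,z')/\pi(z)$ is irreducible for small $\theta$. By symmetry and Jensen's inequality,
$$
\sum_{z,z'}\pi(z,z')\log\frac{\pi(z,z')/\pi(z)}{\theta^dp_h(z,z')}
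=\log c+\sum_z\pi(z)\log\frac{\theta^d\varphi(z)^2}{\pi(z)}\le h\mathcal E(\varphi)+Ch^2 .
$$
Call $z_0=0,z_1,\dots,z_J$ *typical* if, for all $j\le J$, each pair $(z,z')$ occurs $j\pi(z,z')+o(J)$ times among the first $j$ transitions. By the ergodic theorem, the error term can be chosen so that the chain is typical with probability tending to one. Therefore
$$
\sum_{\text{typical}}\ \prod_{j<J}\theta^dp_h(z_j,z_{j+1})\ge\exp\{-s_N(t\mathcal E(\varphi)+Ch)\}. \tag{7.1}
$$

Fix a typical skeleton, and append a fixed point $z_{J+1}$ at distance at least $1$ from $D$. Put $x_0=0$. For $j\ge1$, choose $x_j$ independently and uniformly among the even lattice points in the half-open cube of side $\theta N$ centred at $Nz_j$. Join $x_j$ to $x_{j+1}$ by independent $n$-step bridges $\omega_j$, for $0\le j\le J$. Let $\mathbb Q$ be the law of the concatenation.

By the local limit theorem, as measures on paths with this skeleton,
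$$
\mathbb P\ge c(h,\theta)\prod_{j<J}\big(e^{-h^2}\theta^dp_h(z_j,z_{j+1})\big)\cdot\mathbb Q. \tag{7.2}
$$

**Step 2: a sufficient condition for tameness.** Let $A_j$ consist of $\mathrm{LE}(\omega_j)$ and the vertices visited in the first and last $\tau$ steps of $\omega_j$. Call $\omega_j$ *regular* if
$$
\operatorname{cap}\omega_j\le2C_0nc_N,\qquad \operatorname{cap}A_j\le(1+h)nc_N,
$$
and, when $j<J$, $\omega_j/N$ stays within distance $3h^{1/3}$ of $z_j$.

The *$j$-th triple* is the concatenation of $\omega_{j-1},\omega_j,\omega_{j+1}$, omitting missing bridges. Define two kinds of bad event.

* $\mathcal B_j$: the bridge $\omega_j$ is not regular, or the $j$-th triple has $\tau$ consecutive times without a cut time.
* $\mathcal B_{ij}$, for $j\ge i+2$: both $\omega_i$ and $\omega_j$ are regular, and $\omega_j$ meets $A_i$.

Suppose that no bad event occurs. We claim the concatenation is tame. Choose a cut time $k_j\in((j+1)n-\tau,(j+1)n]$ of the $j$-th triple, with $k_{-1}=-1$ and $k_J=(J+1)n$. Let $\sigma_j=S[k_{j-1}+1,k_j]$.

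The $j$-th triple also has a cut time in $(jn,jn+\tau]$. So (T1) and (T3) give $\mathrm{LE}(\sigma_j)\subset A_{j-1}\cup A_j$, where $A_{-1}=\varnothing$. The path after time $k_j$ avoids $\mathrm{LE}(\sigma_j)$. Up to time $(j+2)n$ this holds because $k_j$ is a cut time, and afterwards because no event $\mathcal B_{ij'}$ occurs.

Thus the retained times of the whole path are those of the pieces $\sigma_j$. They include all cut times of the $j$-th triple in $(k_{j-1},k_j]$, so the path is tame.

For small $h$, regularity gives $Jn<T\le(J+1)n$, so $\mathcal T$ holds. By typicality, $L[0,T)$ is within $Ch^{1/3}$ of $\phi^2dx$ in the bounded-Lipschitz distance.

**Step 3: probabilities of the bad events.** The increments of each triple have a density with respect to simple random walk that is bounded in terms of $h$ and $\theta$. So (2.2)–(2.4) and the Gaussian tail bound for Brownian bridges give $\mathbb Q(\mathcal B_j)\le h^2$ for large $N$.

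Next let $g\ge0$ be bounded and Lipschitz. We claim that, for large $N$ and uniformly over $A$ with $\operatorname{cap}A\le2C_0nc_N$,
$$
2N^{-d}\sum_{x\text{ even}}g(x/N)\,\mathbb P_x(S[0,n]\cap A\ne\varnothing)\le hN^{2-d}\sum_ye_A(y)\big(g(y/N)+C_g\sqrt h\big). \tag{7.3}
$$
Here $C_g$ depends only on the Lipschitz and supremum norms of $g$.

The probability that the last visit to $A$ occurs in $[0,n]$ is $\sum_{k\le n}P^ke_A(x)$. For each $y\in A$, parity allows at most $n/2+1$ values of $k$. By reversibility, these terms give the right side of (7.3).

It remains to bound the paths that hit $A$ both by time $n$ and later. Let $\Sigma'$ be the sum over all $x$ of this probability, and let $\Sigma=\sum_x\mathbb P_x(S[0,n]\cap A\neq\varnothing)$. Then
$$
\Sigma\le(n+1)\operatorname{cap}A+\Sigma',\qquad \Sigma'\le\varepsilon\Sigma+\#\{u_A>\varepsilon\}.
$$
Since $\operatorname{cap}A=o(N^{d-2})$, (2.1) gives $\Sigma'=o(n\operatorname{cap}A)$. This proves (7.3).

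For $1\le j<J$, the law of $\omega_j$ depends only on its *type* $(z_j,z_{j+1})$. Let $\overline{\mathbb Q}$ be the $\pi$-mixture of these laws. By the local limit theorem and $2\varphi(z)\varphi(z')\le\varphi(z)^2+\varphi(z')^2$, a path from an even point $x$ to $x'$ has $\overline{\mathbb Q}$-probability at most
$$
N^{-d}(2d)^{-n}\big(g(x/N)+g(x'/N)\big),\qquad g=\varphi^2+Ch .
$$
By reversibility, (7.3) therefore bounds $\overline{\mathbb Q}(\omega\cap A\ne\varnothing)$. For a fixed regular $\omega_i$ we obtain
$$
\overline{\mathbb Q}(\omega\cap\omega_i\ne\varnothing)\le\frac{Ch^2}{s_N},\qquad
\overline{\mathbb Q}(\omega\cap A_i\ne\varnothing)\le\frac{h^2}{s_N}\big(\varphi(z_i)^2+Ch^{1/3}\big)\quad(i<J). \tag{7.4}
$$
The bridges $\omega_i$ and $\omega_j$ are independent when $j\ge i+2$. For $j\ge1$, each path has probability at most $C(h,\theta)N^{-d}(2d)^{-n}$ under the law of $\omega_j$. So (7.3) gives $\mathbb Q(\mathcal B_{ij})\le C(h,\theta)/s_N$.

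Typicality now allows us to replace sums over indices by averages over $\pi$. From (7.4), uniformly in $i$,
$$
\sum_j\mathbb Q(\mathcal B_{ij})+\sum_j\mathbb Q(\mathcal B_{ji})\le Ch,\qquad
\sum_{i,j}\mathbb Q(\mathcal B_{ij})\le s_N\Big(\frac{t^2}2\int\varphi^4+Ch^{1/3}\Big). \tag{7.5}
$$

**Step 4: the local lemma.** We use the following form [AS, Lemma 5.1.1]. Suppose that finitely many events have a dependency graph, and that numbers $y_{\mathcal B}\in[0,1)$ satisfy $\mathbb Q(\mathcal B)\le y_{\mathcal B}\prod_{\mathcal B'\sim\mathcal B}(1-y_{\mathcal B'})$. Then none of the events occurs with probability at least $\prod_{\mathcal B}(1-y_{\mathcal B})$.

Join two bad events if they involve bridges whose indices differ by at most one. This is a dependency graph. By Step 3, the probabilities in each neighbourhood sum to at most $C_1h$. So $y_{\mathcal B}=(1+4C_1h)\mathbb Q(\mathcal B)$ works for small $h$. With (7.5) we get
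$$
\mathbb Q(\text{no bad event})\ge\exp\Big\{-s_N\Big(\frac{t^2}2\int\varphi^4+Ch^{1/3}\Big)\Big\}.
$$
Different skeletons give disjoint sets of paths. Combine this bound with (7.1) and (7.2), and let $h\to0$ diagonally. ∎

## 8. Proofs of the theorems

### Theorem 1(a)

The upper bound follows from Lemma 3, Proposition 6 and (2.5).

For the lower bound, take a trial function with $\lambda_1(H_0+\phi^2)>q$. Intersect the event of Proposition 7 with $\Omega_N$, choosing $t_*>\int\phi^2$ and $\Theta>\mathcal I(\phi^2dx)$. On this intersection, $\Lambda(K)\to\lambda_1(H_0+\phi^2)$ uniformly, by Proposition 5 and Lemma 4. So $\mathcal J(K)$ is bounded there, and Lemma 3 gives
$$
\liminf s_N^{-1}\log Z_N\ge q\int\phi^2-\mathcal I(\phi^2dx).
$$
If $q>\lambda_1(H_0)$, let $\phi$ approximate $(1+\varepsilon)\Psi$ boundedly. This is allowed because $\lambda_1(H_0+(1+\varepsilon)^2\Psi^2)>q$, and the eigenvalue is continuous in the potential in $L^{d/2}$. Then let $\varepsilon\to0$.

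If $q\le\lambda_1(H_0)$, every trial function is allowed, and we let $\phi\to0$.

In both cases the lower bound is $\frac12\int\Psi^4$. In particular $Z_N>0$ for large $N$.

### Theorem 1(b) and (c)

Sample $\gamma$ from $\mathbb P_N^{(m)}$. Then sample $S$ from its ordinary conditional law given $\gamma$, reweighted by $a^T1_{\mathcal T}$. Call the joint law $\widehat{\mathbb P}$. By Lemma 3 and part (a), for every nonnegative random variable $W$,
$$
\widehat{\mathbb E}W\le\exp\Big\{-s_N\Big(\tfrac12\int\Psi^4-o(1)\Big)\Big\}\,\mathbb E[a^TW;\mathcal T]. \tag{8.1}
$$
Proposition 6 and (2.5) now show that, for each $r$,
$$
\mathbf L(T)\to(r^{-1}\Psi^2dx,\dots,r^{-1}\Psi^2dx)\quad\text{in }\widehat{\mathbb P}\text{-probability}. \tag{8.2}
$$
In particular, $T/n_N\to t:=\int\Psi^2$. Take $t_*=t+1$ and $\Theta>qt_*$. Then (8.1) gives $\widehat{\mathbb P}(\Omega_N)\to1$. Proposition 5 with $n=n'=T$, together with Lemma 4, proves (b) and (c).

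### Theorem 1(d)

Fix a bounded continuous $F$ on $C([0,R_0],\mathbb R^d)$ with $\mathbb EF(\mathcal X)=0$. We first show that
$$
\Xi:=\int_0^{T/N^2}F(X_{u+\cdot})\,du=o(s_N)\quad\text{in }\widehat{\mathbb P}\text{-probability}. \tag{8.3}
$$

**Step 1: a transfer operator.** Define operators on $L^2(D)$ by
$$
\mathcal A_\beta f(x)=\mathbb E_x\Big[e^{\beta R_0F(B)+\int_0^{R_0}(q-\Psi^2(B_u))du}f(B_{R_0});T_D>R_0\Big].
$$
This family is analytic in $\beta$ in operator norm. The operator $\mathcal A_0=e^{-R_0H}$ has a simple isolated top eigenvalue $1$. By (1.1), the derivative of that eigenvalue at $\beta=0$ is $R_0\mathbb EF(\mathcal X)=0$. So $\mathcal A_\beta$ has spectral radius $1+O(\beta^2)$.

Up to $O(1)$, the integral $\int_0^{R-R_0}F(B_{u+\cdot})du$ is the average over $v\in[0,R_0]$ of $R_0\sum_{j<\lfloor R/R_0\rfloor-1}F(B_{v+jR_0+\cdot})$. Apply Jensen's inequality to this average and use the Markov property. For small $|\beta|$, and bounded continuous $V\ge0$ and $w$, we get
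$$
\Gamma(V,\beta F-w)\le C\beta^2\qquad\text{whenever }V+w=\Psi^2-q. \tag{8.4}
$$
Here $w$ is evaluated at the starting point of the path.

**Step 2: proof of (8.3).** Fix $k$. By (8.2), there are events $E_N\subset\Omega_N\cap\mathcal T$ with $\widehat{\mathbb P}(E_N)\to1$ on which two limits hold uniformly: $T/n_N\to t$, and each of the first $k-1$ segments of length $tn_N/k$ has occupation measure tending to $k^{-1}\Psi^2dx$.

As in Step 1 of Proposition 6, segment $i$ avoids a set $C_i$ determined by the past, and $C_i\rightsquigarrow V_i=\frac{i-1}k\Psi^2$. Put $w_i=\Psi^2-q-V_i$. Apply (4.1) and (8.4) successively to these segments. The remaining time contributes $O(s_N/k)$ to $\Xi$. We obtain
$$
\limsup\frac1{s_N}\log\mathbb E[a^Te^{\beta\Xi};E_N]\le qt+\frac1k\sum_{i<k}\int w_i\Psi^2+C\beta^2+\frac Ck
\le\frac12\int\Psi^4+C\beta^2+\frac{C}k .
$$
By (8.1), $\widehat{\mathbb E}[e^{\beta\Xi};E_N]\le\exp\{s_N(C\beta^2+C/k+o(1))\}$. Apply Markov's inequality with both signs of $\beta$, taking $|\beta|$ small and then $k$ large. This proves (8.3).

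Consequently, if $U'$ is uniform on $[0,T]$, the process $(X_{U'/N^2+u})_{u\ge0}$ converges in law to $\mathcal X$.

**Step 3: the change of clock.** By Step 3 of Proposition 5, on $\Omega_N$ each good block has $(1+o(1))b\ell_N$ retained times. Every block has at most $Cb\ell_N$, and bad blocks form a vanishing fraction.

So $U'$ can be coupled with the retained time $r_U$ so that they lie in the same block with probability tending to one. For fixed $R$, with probability tending to one, the next $(R+1)N^2/b$ blocks end before $T$ and only a vanishing fraction of them is bad. Hence, in probability,
$$
r_{U+\lfloor u\ell_NN^2\rfloor}=U'+uN^2+o(N^2)\qquad\text{uniformly for }u\le R.
$$
Since $\gamma_j=S_{r_j}$ and $\mathcal X$ is continuous, (d) follows. ∎

### Theorem 2

With $q=0$, Lemma 3 says that $\mathbb P(\mathcal T\mid\gamma)=e^{o(s_N)}$ uniformly in $\gamma$. So we may work on $\mathcal T$.

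By Step 3 of Proposition 6 and by Proposition 5, we may also assume that $T\le t_*n_N$ and that $\Omega_N$ holds. The discarded events have arbitrarily large exponential cost. On the remaining event, Proposition 5(1) and compactness show that the distance between $\nu_N$ and $L[0,T)$ tends to zero uniformly.

The upper bound is then Proposition 6 with $r=1$. The lower bound follows from Proposition 7 and the density of trial functions. ∎

**Remark 8 (below the threshold).** If $q<\lambda_1(H_0)$, then $\mathbb P(T>uN^2)\le Ce^{-(q+\varepsilon)u}$ for some $\varepsilon>0$ and all large $N$. So $a^T$ is uniformly integrable, and the generating function in Lemma 3 shows that $Y$ is proportional to $\mathbb E[a^T\mid\gamma]$. By (K1), (2.2) and Donsker's theorem, the whole curve, run at $\ell_NN^2$ steps per unit time, converges to $B[0,T_D]$ weighted by $e^{qT_D}$. This case is a direct consequence of Lawler's results.
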